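\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\Cw}{\mathcal{C}^{-4}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
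\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Strong Well-Posedness for Systems of Stochastic Heat Equations with Integrable Drifts in the Full Subcritical Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study systems of $d$ stochastic heat equations on the circle, driven by space-time white noise with a Lipschitz, non-degenerate noise coefficient. For drifts in $L_q([0,1];L_p(\R^d))$ we prove strong existence and pathwise uniqueness under the scaling condition $\frac{d}{4p}+\frac1q<\frac34$ alone. This is the Krylov--R\"ockner theorem for the stochastic heat equation, and it is sharp up to the critical line: if the inequality is reversed, even uniqueness in law can fail. The result extends to Morrey drifts and to measures, such as a Dirac mass in the plane. Solutions are Lipschitz in the initial condition in every moment, and H\"older continuous in the drift for a norm of negative order. The proof combines a localized Bismut formula, a dyadic martingale decomposition, and a downward induction on the order of moments.
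\end{abstract}

\tableofcontents

\section{Introduction}

Let $d\ge1$ be an integer, let $\T=\R/\Z$, and let $\dot W$ be an $\R^d$-valued space-time white noise on $[0,1]\times\T$. This paper is about the system
\begin{equation}\label{eq:she}
 \partial_tu=\tfrac12\partial_x^2u+b(t,u)+\sigma(u)\dot W,\qquad u_0=v,
\end{equation}
whose unknown takes values in $\R^d$. It describes an elastic string that moves under a force field $b$ and thermal noise \cite{Fun83}. For Lipschitz coefficients it is solved by Picard iteration \cite{Wal86}. If $\sigma$ is non-degenerate, regularization by noise should allow much worse drifts, and the question is how much worse.

In finite dimensions the answer is suggested by scaling. After the work of Zvonkin \cite{Zvo74} and Veretennikov \cite{Ver80} on bounded drifts, Krylov and R\"ockner \cite{KR05} solved the equation $dX=b(t,X)\,dt+dB$ strongly for Brownian $B$ and $b\in L_qL_p$ with $\frac d{2p}+\frac1q<\frac12$, $p\ge2$. Their theorem was extended to multiplicative noise by Zhang \cite{Zha11} and to Morrey drifts by Krylov \cite{Kry23}. For a fractional Brownian motion with Hurst parameter $H$, the scaling condition is
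\begin{equation}\label{eq:fbm}
 \frac{Hd}p+\frac1q<1-H.
\end{equation}
For $H<1/2$, Butkovsky, L\^e and Matsuda \cite{BLM26} recently obtained strong existence and path-by-path uniqueness under \eqref{eq:fbm} and two further conditions. These come from Girsanov's theorem, and one of them is $p\ge2Hd$. See also \cite{GY26} for strong existence.

Equation \eqref{eq:she} is the basic infinite-dimensional example of the same problem. At a fixed point of space its solution is as rough as a fractional Brownian motion with $H=1/4$, and \eqref{eq:fbm} becomes
\begin{equation}\label{eq:LPS}
 \frac d{4p}+\frac1q<\frac34 .
\end{equation}
The literature we know of stays far from this condition. Gy\"ongy and Pardoux \cite{GP93a,GP93b} treated $d=1$ with additive noise and bounded or suitably integrable drifts, and multiplicative noise was included in \cite{BGP94,AG01}. These works use the comparison principle, which is not available for systems. Path-by-path uniqueness for bounded drifts is proved in \cite{BM19}. With the stochastic sewing lemma \cite{Le20}, Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} reached strong well-posedness for drifts of Besov regularity down to $-1$, including finite measures on $\R$. Dareiotis, Holland and L\^e \cite{DHL} obtained it above $-1$ for a regular multiplicative coefficient. For additive noise, Butkovsky and Mytnik \cite{BM24} proved uniqueness in law above $-3/2$. All these results are stated for $d=1$. Since $L_p(\R^d)$ has H\"older--Besov regularity $-d/p$, the two thresholds correspond to $d/p=1$ and $d/p=3/2$, while \eqref{eq:LPS} allows $d/p<3$. General Hilbert space results apply to systems with additive noise, but they concern bounded drifts and almost all initial conditions \cite{DFPR13}, or H\"older drifts \cite{ABGS}.

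The value $-1$ is the threshold $1-\frac1{2H}$ of Catellier and Gubinelli \cite{CG16} at $H=1/4$, below which the fractional equation can be unstable \cite{HR26}. The argument of \cite{BLM26} passes this threshold by using the integrability of $b$. It relies on Girsanov's theorem, whereas under \eqref{eq:LPS} the drift need not be locally square integrable.

We prove that \eqref{eq:LPS} alone implies strong existence and pathwise uniqueness for \eqref{eq:she}, for every $d$ and with multiplicative noise (Theorem~\ref{thm:main}). The condition is optimal up to equality (Theorem~\ref{thm:sharp}). The same proof covers Morrey functions and measures (Theorem~\ref{thm:measure}) and gives stability estimates (Theorem~\ref{thm:stab}).

Section~\ref{sec:results} contains the statements and an outline of the proofs, and Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:key} bounds expectations of functions of the solution and their gradients. Section~\ref{sec:moment} proves the central estimate, a bound on the linearized equation that does not involve derivatives of $b$. Solutions are constructed and identified in Section~\ref{sec:exist}, and the theorems are deduced in Section~\ref{sec:proofs}. Two approximation lemmas are in Appendix~\ref{app}.

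\section{Main results}\label{sec:results}

We work on the time interval $[0,1]$; any finite horizon is reached by iteration. Let $g_t$ be the heat kernel of $\frac12\partial_x^2$ on $\T$, let $S_t$ be convolution with $g_t$, and let $\CC=C(\T;\R^d)$. We write $P_Q$ for convolution on $\R^d$ with the centered Gaussian density of covariance $Q$, and $P_\rho=P_{\rho\Id}$ for $\rho>0$. Throughout, $\sigma\colon\R^d\to\R^{d\times d}$ satisfies, for some $\Lambda<\infty$,
\begin{equation}\label{eq:sigma}
 |\sigma(z)|+|\sigma(z)^{-1}|\le\Lambda,\qquad|\sigma(z)-\sigma(z')|\le\Lambda|z-z'| .
\end{equation}
For a continuous adapted random field $u$ we put
\[
 U^f[u]_t=\int_0^tS_{t-r}f(r,u_r)\,dr,\qquad
 Z[u]_t(x)=\int_0^t\!\!\int_\T g_{t-r}(x-y)\sigma(u_r(y))\,W(dr,dy),
\]
and we take the continuous version of $Z[u]$.

Let $b$ be a Borel function and $v\in\CC$. A \emph{weak solution} is a continuous $(\F_t)$-adapted field $u\colon[0,1]\times\T\to\R^d$, on a filtered probability space with an $(\F_t)$-white noise $W$, such that almost surely $\int_0^1\int_\T|b(r,u_r(y))|\,dy\,dr<\infty$ and
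\begin{equation}\tag{Eq($v;b$)}\label{Eq}
 u_t=S_tv+U^b[u]_t+Z[u]_t\quad\text{in }L_1(\T),\qquad t\in[0,1].
\end{equation}
It is \emph{strong} if it is adapted to the augmented filtration of $W$. \emph{Pathwise uniqueness} means that two weak solutions with the same $v$ and $W$, possibly for different filtrations, are indistinguishable.

For a locally integrable function or a Radon measure $f$ on $\R^d$, and $\alpha\ge0$, define the Morrey norm
\[
 \|f\|_{\M^\alpha}=\sup_{z\in\R^d,\ 0<\rho\le1}\rho^{\alpha-d}\int_{B(z,\rho)}|f| .
\]
We write $L_q\M^\alpha$ for the measurable families $b(t)$, $t\in[0,1]$, with $\|b(\cdot)\|_{\M^\alpha}\in L_q([0,1])$. By H\"older's inequality, $L_qL_p\subset L_q\M^{d/p}$. Our only condition on the parameters is
\begin{equation}\label{eq:par}
 \alpha\ge0,\qquad q\in[1,\infty],\qquad\kappa:=\frac34-\frac\alpha4-\frac1q>0 .
\end{equation}

\begin{theorem}[Strong existence and pathwise uniqueness]\label{thm:main}
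Assume \eqref{eq:sigma} and \eqref{eq:par}, and let $b\in L_q\M^\alpha$ be a Borel function. Then for every $v\in\CC$, \ref{Eq} has a strong solution and pathwise uniqueness holds. In particular, this is so for every Borel $b\in L_q([0,1];L_p(\R^d))$ with $p,q\in[1,\infty]$ satisfying \eqref{eq:LPS}.
\end{theorem}

No regularity or moment condition is imposed on the competing solutions, and $b$ may be any Borel representative of its class.

\begin{theorem}[Optimality]\label{thm:sharp}
Assume \eqref{eq:sigma}, and let $p,q\in[1,\infty]$ satisfy $\frac d{4p}+\frac1q>\frac34$. There is a Borel $b\in L_q([0,1];L_p(\R^d))$ for which {\rm Eq($0;b$)} has two weak solutions with mutually singular laws.
\end{theorem}

When $b$ is a measure, the drift term is defined through the mollifying sequence
\begin{equation}\label{eq:moll}
 b^n(t)=\I_{\{\|b(t)\|_{\M^\alpha}\le n\}}P_{1/n}b(t).
\end{equation}
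The next definition follows \cite{BC03,ABLM}, with a finite variation requirement in the spirit of \cite{BLMy}.

\begin{definition}\label{def:reg}
A continuous adapted field $u$ is a \emph{regularized solution} of \ref{Eq} if the random variables $\int_0^1\int_\T|b^n(r,u_r(y))|\,dy\,dr$ are bounded in probability and
\[
 \sup_{t\le1}\|u_t-S_tv-U^{b^n}[u]_t-Z[u]_t\|_{L_1(\T)}\to0\quad\text{in probability}.
\]
\end{definition}

\begin{theorem}[Measure-valued drifts]\label{thm:measure}
Assume \eqref{eq:sigma} and \eqref{eq:par}, and let $b\in L_q\M^\alpha$ take values in the $\R^d$-valued Radon measures. For every $v\in\CC$ there is a strong regularized solution, and pathwise uniqueness holds among regularized solutions. If $b$ is a function, this solution is the one of Theorem~\ref{thm:main}.
\end{theorem}

We denote this solution by $u[v,b]$. Drifts are compared in the norm $\|f\|_{\Cw}=\sup_{0<\rho\le1}\rho^2\|P_\rho f\|_\infty$, the H\"older--Besov norm of order $-4$.

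\begin{theorem}[Stability]\label{thm:stab}
Assume \eqref{eq:sigma} and \eqref{eq:par}, and let $b,\tilde b$ have norm at most $K$ in $L_q\M^\alpha$. For every $m\ge1$, $v,\tilde v\in\CC$, $t\in(0,1]$ and $x\in\T$,
\begin{gather}
 \|u[v,b]_t(x)-u[\tilde v,b]_t(x)\|_{L_m(\Omega)}\le C_m\int_\T t^{-1/2}e^{-|x-y|/\sqrt t}\,|v(y)-\tilde v(y)|\,dy,\label{eq:stab1}\\
 \E\sup_{t,x}|u[v,b]_t(x)-u[v,\tilde b]_t(x)|\le C\|b-\tilde b\|_{L_1\Cw}^{\eta}.\label{eq:stab2}
\end{gather}
Here $\eta>0$ depends on $\alpha,q$, the constant $C$ depends on $d,\Lambda,\alpha,q,K$, and $C_m$ depends also on $m$.
\end{theorem}

\subsection{On parameters}

The rescaled field $\lambda^{-1/2}u_{\lambda^2t}(\lambda x)$ solves an equation of the same form with drift $\lambda^{3/2}b(\lambda^2t,\lambda^{1/2}z)$. This multiplies the $L_qL_p$ norm of the drift by $\lambda^{2\kappa}$, where $\alpha=d/p$. Thus \eqref{eq:par} says exactly that the drift vanishes at small scales. For time-independent drifts it reads $\alpha<3$, which covers the following examples.
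\begin{enumerate}[(a)]
\item $b(z)=\pm z|z|^{-1-\alpha}$ with $\alpha<\min(3,d)$. The singularity is relevant, since the free string hits points when $d\le5$ \cite{MT02}.
\item Any number of strings in $\R^3$ with pair forces of size $|u^i-u^j|^{-\alpha}$, $\alpha<3$, attractive or repulsive. This includes Coulomb forces.
\item Any finite vector measure if $d\le2$. Taking $b=a\delta_0$ gives the skew stochastic heat equation of \cite{ABLM} with multiplicative noise, and its planar version.
\end{enumerate}
At $H=1/4$, the condition $p\ge2Hd$ of \cite{BLM26} is $d/p\le2$. Neither of the two additional conditions of that paper is needed for \eqref{eq:she}. Our proof uses the space variable in an essential way, so it does not remove them for the fractional equation. We also do not treat the critical line $\kappa=0$, or path-by-path uniqueness.

\subsection{Strategies of proofs}

\textbf{The linearized equation.} For smooth coefficients, let $G$ be the kernel of the derivative of $u$ with respect to its initial condition. It solves a linear equation with potential $\nabla b(u)$. We bound all moments of $G$ in terms of $\|b\|_{L_q\M^\alpha}$ only (Proposition~\ref{prop:kernel}). As in the proof of the stochastic sewing lemma \cite{Le20}, we split the integral of $\nabla b(u)G$ into its mean and a sum of martingales indexed by dyadic scales.

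\textbf{Conditional means.} Each step of an expansion around the driftless solution gains only a power $\kappa$ of the time step, and $\kappa$ may be arbitrarily small. We avoid such expansions. The conditional mean of $\nabla b(u)G$ is a derivative of the semigroup of the nonlinear equation. The Bismut--Elworthy--Li formula \cite{EL94,DEZ95} expresses it through $b$ and $G$, with no derivative on $b$. That formula is global in space, and a contraction argument localizes it (Lemma~\ref{lem:grad}).

\textbf{Fluctuations.} To bound the square functions of the martingales, we use the randomness of the conditional means and not only their supremum. This idea is taken from \cite{BLM26}. We add to it that, at a fixed time, only a small part of the string is near the singularities of $b$. A variance identity makes this quantitative (Lemma~\ref{lem:square}).

\textbf{Closing the estimate.} These steps bound the $m$-th moment of $G$ in terms of the $2m$-th, with constants polynomial in $m$. We work on time intervals whose length is a negative power of $m$. For very large $m$ the bound is then trivial, because $b$ is smooth, and we descend from $2m$ to $m$.

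\textbf{Uniqueness.} An arbitrary solution solves a smooth equation with a forcing term. We propagate this forcing with the bound on $G$, by the telescoping argument familiar from the error analysis of one-step schemes (Lemma~\ref{lem:force}). This requires no a priori estimate for the arbitrary solution.

\subsection{Notation}

For $x\in\T$, $|x|$ is the distance to $0$. Matrices carry the operator norm. We write $\|\cdot\|_m$ for the norm of $L_m(\Omega)$ and $\E^r$ for conditional expectation given $\F_r$. A coefficient is \emph{smooth} if it is Borel, infinitely differentiable in $z\in\R^d$, and bounded together with each of its $z$-derivatives.

Increasing $\alpha$ and decreasing $q$ enlarges $L_q\M^\alpha$. We may therefore assume from now on that
\begin{equation}\label{eq:conv}
 q<\infty,\qquad0<\alpha<3,\qquad0<\kappa\le\tfrac14,
\end{equation}
and that the drifts in the theorems belong to $L_q\M^{\alpha'}$ for some $\alpha'\in[0,\alpha)$. We keep the sequence \eqref{eq:moll} defined with the original exponent.

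\textbf{Convention on constants.} All drifts have norm at most $K$ in $L_q\M^\alpha$. Constants $C,c$ depend only on $d,\Lambda,\alpha,q,K$ and on the parameters indicated. Constants $C'$ may also depend on the bounds for a smooth drift and its derivatives.

\section{Preliminaries}\label{sec:prelim}

\subsection{Kernels and Morrey norms}

For $\lambda>0$ and $\tau\in(0,1]$ let $k^\lambda_\tau(x)=\tau^{-1/2}e^{-\lambda|x|/\sqrt\tau}$. Then $g_\tau\le C_\lambda k^\lambda_\tau$ and $\int_\T k^\lambda_\tau\le2/\lambda$. Given $x,z\in\T$ and $0<r<T\le1$, put
\[
 \phi_r(y)=\sqrt T\,k^1_{T-r}(x-y)\,k^1_r(y-z).
\]
The triangle inequality gives
\begin{equation}\label{eq:bridge}
\begin{gathered}
 k^{\lambda+1}_{T-r}(x-y)\,k^{\lambda+1}_r(y-z)\le k^\lambda_T(x-z)\,\phi_r(y),\\
 \int_\T\phi_r\le3,\qquad\phi_r\le2\,\bigl(r\wedge(T-r)\bigr)^{-1/2}.
\end{gathered}
\end{equation}

Covering $\R^d$ by small cubes, and using translation invariance, we have for $\rho$ in a bounded range
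\begin{equation}\label{eq:Pf}
 P_\rho|f|\le C\rho^{-\alpha/2}\|f\|_{\M^\alpha},\qquad\|P_\rho|f|\|_{\M^\alpha}\le\|f\|_{\M^\alpha}.
\end{equation}
Separating small and large balls, we have for $0\le\alpha'<\alpha$ and $\rho\in(0,1]$
\begin{equation}\label{eq:interp}
 \|f\|_{\M^\alpha}\le\rho^{\alpha-\alpha'}\|f\|_{\M^{\alpha'}}+\rho^{-d}\|f\|_{L_1(\R^d)}.
\end{equation}

\begin{remark}\label{rem:borel}
Suppose that a probability measure $\mu$ satisfies $\int f\,d\mu\le A\|f\|_{\M^\alpha}$ for all smooth $f\ge0$. Then it does so for all Borel $f\ge0$. Indeed, the bound extends to indicators of open sets, so $\mu$ is absolutely continuous by \eqref{eq:interp} with $\alpha'=0$. Now apply the bound to $P_\rho(f\wedge n)$ and let $\rho\to0$, then $n\to\infty$.
\end{remark}

For a smooth drift $b$ we set
\[
 \bar b=(1+|b|^2)^{1/2},\qquad\beta(r)=\|\bar b(r)\|_{\M^\alpha},\qquad f_r=\bar b(r)/\beta(r).
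\]
Thus $f_r$ is smooth and positive, $\|f_r\|_{\M^\alpha}=1$, $|b(r)|\le\beta(r)f_r$ and $\|\beta\|_{L_q}\le C$. Since $\frac{1+\alpha}4+\frac1q=1-\kappa$, H\"older's inequality gives, for every interval $I\subset[0,1]$ and every $a$,
\begin{equation}\label{eq:holder}
 \int_I\beta(r)|r-a|^{-\frac{1+\alpha}4}\,dr\le C|I|^\kappa .
\end{equation}

\subsection{Auxiliary estimates for stochastic processes}

Let $m\ge2$ be an integer. For predictable $\varphi$, the Burkholder--Davis--Gundy and Minkowski inequalities give
\begin{equation}\label{eq:bdg}
 \Bigl\|\iint\varphi\,dW\Bigr\|_m\le C\sqrt m\Bigl(\iint\|\varphi(r,y)\|_m^2\,dy\,dr\Bigr)^{1/2}.
\end{equation}
If $(Y_j)$ is adapted to a filtration $(\G_j)$, then
\begin{equation}\label{eq:burk}
 \Bigl\|\sum_j\bigl(Y_j-\E[Y_j|\G_{j-1}]\bigr)\Bigr\|_m\le Cm^2\Bigl\|\Bigl(\sum_j|Y_j|^2\Bigr)^{1/2}\Bigr\|_m .
\end{equation}
This follows from Burkholder's square function inequality, whose constant is $m-1$ \cite{Bur88}, and the dual form of Doob's inequality, $\|\sum\E[\xi_j|\G_{j-1}]\|_{m/2}\le\frac m2\|\sum\xi_j\|_{m/2}$ for $\xi_j\ge0$. Finally, we have Khasminskii's estimate: if $\xi_j\ge0$ is adapted, then
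\begin{equation}\label{eq:khas}
 \E\Bigl[\sum_{i\ge j}\xi_i\Bigm|\G_j\Bigr]\le A\ \text{ for all }j\quad\Longrightarrow\quad\Bigl\|\sum_j\xi_j\Bigr\|_m\le mA .
\end{equation}
To see this, bound $(\sum\xi_j)^m$ by $m!\sum_{j_1\le\dots\le j_m}\xi_{j_1}\cdots\xi_{j_m}$ and condition successively. The same holds for time integrals in place of sums.

\subsection{Equations with smooth coefficients}

Let $b$ and $\sigma$ be smooth, and let $(\F_t)$ be the augmented filtration of $W$. Let $u=u^{s,v}$ be the solution started from $v\in\CC$ at time $s$, and let $\sigma_j$ be the columns of $\sigma$. For $s\le a<t$, let $G_{a,t}(x,z)\in\R^{d\times d}$ solve
\begin{equation}\label{eq:G}
\begin{aligned}
 G_{a,t}(x,z)={}&g_{t-a}(x-z)\Id+\int_a^t\!\!\int_\T g_{t-r}(x-y)\nabla b(r,u_r(y))G_{a,r}(y,z)\,dy\,dr\\
 &+\sum_j\int_a^t\!\!\int_\T g_{t-r}(x-y)\nabla\sigma_j(u_r(y))G_{a,r}(y,z)\,W^j(dr,dy).
\end{aligned}
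\end{equation}
We write $G^v_{s,t}$ when $a=s$. The product $g_{t-r}(x-y)g_{r-a}(y-z)$ equals $g_{t-a}(x-z)$ times a probability density in $y$, the density of a Brownian bridge, which is bounded by $C((r-a)\wedge(t-r))^{-1/2}$. Picard iteration and \eqref{eq:bdg} therefore give a unique solution, with
\begin{equation}\label{eq:apriori}
 \|G^v_{s,t}(x,z)\|_m\le2g_{t-s}(x-z)\quad\text{if }t-s\le\frac c{\|\nabla b\|_\infty+m^2}.
\end{equation}
We use three standard facts. They follow by differentiating the equation and using uniqueness for \eqref{eq:G}; see \cite[Chapter 3]{Wal86} and \cite[Section 2.4]{Nua06}.
\begin{enumerate}[(F1)]
\item The derivative in $L_m(\Omega)$ of $v\mapsto u^{s,v}_t(x)$ in a direction $h\in\CC$ is $\int G^v_{s,t}(x,z)h(z)\,dz$.
\item For $s<r<t$ we have $G_{s,t}(x,z)=\int G_{r,t}(x,y)G_{s,r}(y,z)\,dy$. The conditional law of $(u_t,G_{r,t})$ given $\F_r$ is the law of $(u^{r,w}_t,G^w_{r,t})$ at $w=u_r$.
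\item The Malliavin derivative of $u_t(x)$ at $(r,y)$ is $G_{r,t}(x,y)\sigma(u_r(y))$.
\end{enumerate}
By (F2) and Minkowski's inequality, a bound on $\sup_v\|G^v_{s,t}(x,z)\|_m$ is obtained by convolving such bounds for $[s,r]$ and $[r,t]$. In particular \eqref{eq:apriori} holds for all $s<t$ with $C'_m$ in place of $2$, and with $C_m$ if $b=0$. The next observation is a form of Davies' argument for Gaussian tails \cite{Dav87}.

\begin{lemma}\label{lem:compose}
Suppose that $\sup_v\|G^v_{s,t}(x,z)\|_m\le Ak^1_{t-s}(x-z)$ whenever $t-s\le\delta$. Then for each $j\in\N$,
\[
 \sup_v\|G^v_{s,t}(x,z)\|_m\le(4A)^j\sqrt j\;k^{\sqrt j/2}_{t-s}(x-z)\quad\text{whenever }t-s\le j\delta .
\]
\end{lemma}
\begin{proof}
With $\tau=t-s$, the left side is bounded by the $j$-fold convolution of $Ak^1_{\tau/j}$. Write $k^1_{\tau/j}(y)=k^{1/2}_{\tau/j}(y)\exp(-\sqrt j|y|/(2\sqrt\tau))$. Apply the triangle inequality to the exponential factors, and use $\int k^{1/2}_{\tau/j}\le4$ and $k^{1/2}_{\tau/j}\le\sqrt{j/\tau}$.
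\end{proof}

For smooth $f\colon\R^d\to\R$ define the row vector
\[
 \Gamma^f_{s,t}(v;x,z)=\E\bigl[\nabla f(u^{s,v}_t(x))\,G^v_{s,t}(x,z)\bigr].
\]
For $s<r<t$, (F2) gives
\begin{equation}\label{eq:chain}
 \E^r\bigl[\nabla f(u_t(x))G_{s,t}(x,z)\bigr]=\int_\T\Gamma^f_{r,t}(u_r;x,y)\,G_{s,r}(y,z)\,dy .
\end{equation}
For $s\le a\le r\le t$, (F3) and the Clark--Ocone formula give
\begin{equation}\label{eq:clark}
 \E^rf(u_t(x))=\E^af(u_t(x))+\int_a^r\!\!\int_\T\Gamma^f_{\rho,t}(u_\rho;x,y)\,\sigma(u_\rho(y))\,W(d\rho,dy).
\end{equation}

\section{Key bounds on integral functionals}\label{sec:key}

The coefficients are smooth until Remark~\ref{rem:lip}. We write $\tau=t-s$. All bounds are uniform in the initial condition.

\subsection{The driftless equation}

We freeze the noise coefficient near the final time, as in \cite{FP10,DR14}, and repeat this on every dyadic scale.

\begin{lemma}\label{lem:driftless}
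Let $b=0$. For every bounded continuous $f$ with $\|f\|_{\M^\alpha}\le1$,
\[
 \E|f|(u^{s,v}_t(x))\le C\tau^{-\alpha/4},\qquad|\E f(u^{s,v}_t(x))|\le C\tau^{-1}\|f\|_{\Cw}^{1/16}.
\]
\end{lemma}
\begin{proof}
For $j\ge0$ let $\tau_j=2^{-j}\tau$ and $t_j=t-\tau_j$. Put $u^j_r=S_{r-t_j}u_{t_j}$ for $r\ge t_j$, and
\[
 X_j=u^j_t(x)+\int_{t_j}^t\!\int_\T g_{t-r}(x-y)\sigma(u^j_r(y))\,W(dr,dy).
\]
Then $X_j\to u_t(x)$ in $L_2(\Omega)$. Given $\F_{t_j}$, $X_j$ is Gaussian with covariance between $c\sqrt{\tau_j}\,\Id$ and $C\sqrt{\tau_j}\,\Id$. By \eqref{eq:Pf}, the numbers
\[
 h_j=\tau^{\alpha/4}\sup\bigl\{\E|f|(X_j):f\text{ bounded and continuous},\ \|f\|_{\M^\alpha}\le1\bigr\}
\]
are finite, and $h_0\le C$.

Given $\F_{t_{j+1}}$, both $X_j$ and $X_{j+1}$ are Gaussian. Let $\mu,\mu'$ be their conditional means and $Q,Q'$ their conditional covariances, which are again comparable to $\sqrt{\tau_j}\,\Id$. Explicitly,
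\begin{align*}
 \mu'-\mu&=\int_{t_j}^{t_{j+1}}\!\!\int_\T g_{t-r}(x-y)\bigl(\sigma(u_r(y))-\sigma(u^j_r(y))\bigr)W(dr,dy),\\
 Q'-Q&=\int_{t_{j+1}}^t\int_\T g_{t-r}(x-y)^2\bigl(\sigma\sigma^\top(u^{j+1}_r(y))-\sigma\sigma^\top(u^j_r(y))\bigr)dy\,dr .
\end{align*}
Since $\|u_r(y)-u^j_r(y)\|_6\le C\tau_j^{1/4}$, and likewise for $j+1$, the variable
\[
 R=\tau_j^{-1/4}|\mu'-\mu|+\tau_j^{-1/2}|Q'-Q|
\]
satisfies $\|R\|_6\le C\tau_j^{1/4}$.

The difference of the two Gaussian densities is at most $CR$ times the sum of the Gaussian densities with means $\mu,\mu'$ and covariance $C_1\sqrt{\tau_j}\,\Id$, for a suitable constant $C_1$. This is clear if $R\ge1$, and follows from the mean value theorem if $R\le1$. With $\tilde f=P_{C_1\sqrt{\tau_j}}|f|$, we obtain
\[
 |\E f(X_{j+1})-\E f(X_j)|\le C\,\E\bigl[R\,(\tilde f(\mu)+\tilde f(\mu'))\bigr].
\]
By \eqref{eq:Pf}, $\tilde f\le C\tau_j^{-\alpha/4}$ and $\|\tilde f\|_{\M^\alpha}\le1$. Comparing Gaussian densities again, $\tilde f\le CP_Q\tilde f$. Hence $\E\tilde f(\mu)\le C\E\tilde f(X_j)\le C\tau^{-\alpha/4}h_j$, and the same holds for $\mu'$ with $h_{j+1}$. H\"older's inequality with exponents $6$ and $6/5$, together with $\alpha/24\le1/8$, now gives
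\begin{equation}\label{eq:incr}
 |\E f(X_{j+1})-\E f(X_j)|\le C\,2^{-j/8}\tau^{-\alpha/4}(h_j+h_{j+1})^{5/6}.
\end{equation}
Apply this to $|f|$ and sum over $j$. The number $H=\max_{j\le J}h_j$ satisfies $H\le C+CH^{5/6}$ for every $J$. So $\sup_jh_j\le C$, which proves the first bound.

For the second bound let $\eta=\|f\|_{\Cw}$. We may assume $0<\eta\le1$. We have $|\E f(X_j)|\le\|P_{c\sqrt{\tau_j}}f\|_\infty\le C\tau_j^{-1}\eta$. Adding the tail of the series \eqref{eq:incr} gives $|\E f(u_t(x))|\le C\tau^{-1}(2^j\eta+2^{-j/8})$. Choose $2^j$ comparable to $\eta^{-1/2}$.
\end{proof}

\subsection{A localized Bismut estimate}

\begin{lemma}\label{lem:grad}
Let $n\ge2$ be an integer, $\theta=1/n$ and $\delta\le1$. Suppose that for all $v,x,z$, all Borel $f$ and all $0<t-s\le\delta$,
\begin{equation}\label{eq:hyp}
 \E|f|(u^{s,v}_t(x))\le A\tau^{-\alpha/4}\|f\|_{\M^\alpha},\qquad\|G^v_{s,t}(x,z)\|_n\le Ak^{10}_\tau(x-z).
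\end{equation}
Then there is $C=C(A,n)$ such that for smooth $f$ and $0<t-s\le\delta$,
\begin{equation}\label{eq:grad}
 |\Gamma^f_{s,t}(v;x,z)|\le C\tau^{-\frac{1+\theta\alpha}4}\|f\|_{\M^\alpha}^\theta\bigl(\E|f|(u^{s,v}_t(x))\bigr)^{1-\theta}k^5_\tau(x-z).
\end{equation}
In particular,
\begin{equation}\label{eq:grad0}
 |\Gamma^f_{s,t}(v;x,z)|\le C\tau^{-\frac{1+\alpha}4}\|f\|_{\M^\alpha}k^5_\tau(x-z).
\end{equation}
\end{lemma}
\begin{proof}
Fix $t$, $x$, $\eps>0$ and $f$ with $\|f\|_{\M^\alpha}=1$. Put $M_s(v)=\eps+\E|f|(u^{s,v}_t(x))$. Let $B$ be the least constant such that
\[
 |\Gamma^f_{s,t}(v;x,z)|\le B\,\tau^{-\frac{1+\theta\alpha}4}M_s(v)^{1-\theta}k^5_\tau(x-z)
\]
for all $v,z$ and all $s$ with $0<t-s\le\delta$. It is finite, because $M_s\ge\eps$ and $|\Gamma^f_{s,t}|\le C'\|\nabla f\|_\infty g_\tau$. We bound $B$ independently of $\eps$ and $f$. Let $r=s+\tau/2$ and $u=u^{s,v}$.

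\textbf{Step 1: near the diagonal.} Define
\[
 \mathcal W=\frac4\tau\int_{s+\tau/4}^r\int_\T\bigl(\sigma(u_\rho(y))^{-1}G_{s,\rho}(y,z)\bigr)^\top W(d\rho,dy),\qquad F=\E^rf(u_t(x)).
\]
By \eqref{eq:clark}, It\^o's isometry and \eqref{eq:chain},
\[
 \E[F\,\mathcal W^\top]=\frac4\tau\int_{s+\tau/4}^r\E\int_\T\Gamma^f_{\rho,t}(u_\rho;x,y)G_{s,\rho}(y,z)\,dy\,d\rho=\Gamma^f_{s,t}(v;x,z).
\]
By \eqref{eq:bdg} and \eqref{eq:hyp}, $\|\mathcal W\|_n\le C\tau^{-3/4}$. Moreover $|F|\le C\tau^{-\alpha/4}$ and $\E|F|\le M_s(v)$, so that $\|F\|_{n/(n-1)}\le C\tau^{-\theta\alpha/4}M_s(v)^{1-\theta}$. For $|x-z|\le R\sqrt\tau$ it follows that
\[
 |\Gamma^f_{s,t}(v;x,z)|\le Ce^{5R}\,\tau^{-\frac{1+\theta\alpha}4}M_s(v)^{1-\theta}k^5_\tau(x-z).
\]

\textbf{Step 2: away from the diagonal.} By the Markov property, $\E M_r(u_r)=M_s(v)$. H\"older's inequality then gives
\[
 \E\bigl[M_r(u_r)^{1-\theta}|G_{s,r}(y,z)|\bigr]\le AM_s(v)^{1-\theta}k^{10}_{\tau/2}(y-z).
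\]
Take expectations in \eqref{eq:chain} and use the definition of $B$ on $[r,t]$:
\[
 |\Gamma^f_{s,t}(v;x,z)|\le CB\,\tau^{-\frac{1+\theta\alpha}4}M_s(v)^{1-\theta}\,(k^5_{\tau/2}*k^{10}_{\tau/2})(x-z).
\]
Since $5\sqrt2>7$, we have $k^5_{\tau/2}*k^{10}_{\tau/2}\le Ck^5_{\tau/2}\le Ck^7_\tau$. For $|x-z|>R\sqrt\tau$, this is at most $Ce^{-2R}k^5_\tau(x-z)$.

The two steps give $B\le\max(Ce^{5R},Ce^{-2R}B)$. Choose $R$ with $Ce^{-2R}\le1/2$, and let $\eps\to0$.
\end{proof}

\subsection{Additive functionals of the solution}

\begin{proposition}\label{prop:kry}
Let $\epsilon=\kappa/128$. For every Borel $f$,
\begin{equation}\label{eq:kry}
 \E|f|(u^{s,v}_t(x))\le C\tau^{-\alpha/4}\|f\|_{\M^\alpha},
\end{equation}
and for every smooth $f$,
\begin{equation}\label{eq:weak}
 |\E f(u^{s,v}_t(x))|\le C\tau^{-\frac{1+\alpha}4}\|f\|_{\M^\alpha}^{1-\epsilon}\|f\|_{\Cw}^\epsilon .
\end{equation}
\end{proposition}
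\begin{proof}
Let $f$ be smooth with $\|f\|_{\M^\alpha}=1$. For the equation with $b=0$, let $F^0_a(w)=\E f(u^{a,w}_t(x))$ and let $\Gamma^0$ be the kernel $\Gamma^f$. By Lemma~\ref{lem:driftless}, Remark~\ref{rem:borel} and \eqref{eq:apriori}, that equation satisfies \eqref{eq:hyp} with $n=2$ and $\delta=1$. So $\Gamma^0$ obeys \eqref{eq:grad0}.

The smooth drift $b$ is bounded, so Girsanov's theorem turns the driftless solution into the solution $u$ with drift $b$. Take the expectation of the driftless formula \eqref{eq:clark} under the new measure. For $s\le a<t$ this gives
\begin{equation}\label{eq:duh}
 \E f(u_t(x))=\E F^0_a(u_a)+\int_a^t\!\!\int_\T\E\bigl[\Gamma^0_{r,t}(u_r;x,y)\,b(r,u_r(y))\bigr]dy\,dr .
\end{equation}
No estimate on the Girsanov density is needed.

Let $H$ be the best constant in \eqref{eq:kry} for smooth $f\ge0$ and $\tau\le\delta$. It is finite by \eqref{eq:duh} with $a=s$, because $b$ is bounded. Using $|b(r)|\le\beta(r)f_r$ in the same identity, we get
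\[
 \E f(u_t(x))\le C\tau^{-\alpha/4}+CH\int_s^t(t-r)^{-\frac{1+\alpha}4}(r-s)^{-\frac\alpha4}\beta(r)\,dr\le C\tau^{-\alpha/4}(1+H\delta^\kappa).
\]
In the last step we split the integral at its midpoint and used \eqref{eq:holder}. Hence $H\le C$ for a suitable $\delta=c$. The Markov property extends the bound to $\tau\le1$, and Remark~\ref{rem:borel} gives \eqref{eq:kry}.

For \eqref{eq:weak}, we may assume $0<\eta:=\|f\|_{\Cw}\le1$. Use \eqref{eq:duh} with $t-a=\frac\tau2\eta^{1/32}$. By Lemma~\ref{lem:driftless}, the first term is at most $C\tau^{-1}\eta^{1/32}$ in absolute value. By \eqref{eq:kry} and \eqref{eq:holder}, the second is at most $C\tau^{-\alpha/4}(t-a)^\kappa$. Thus $|\E f(u_t(x))|\le C\tau^{-1}\eta^{\kappa/32}$. Take the geometric mean of this bound and \eqref{eq:kry}, with weights $1/4$ and $3/4$.
\end{proof}

\begin{remark}\label{rem:lip}
Let $b$ be smooth and let $\sigma$ satisfy only \eqref{eq:sigma}. For large $n$, $P_{1/n}\sigma$ satisfies \eqref{eq:sigma} with $2\Lambda$ in place of $\Lambda$. By Gr\"onwall's lemma, the corresponding solutions converge in every $L_m(\Omega)$ at each point. With Remark~\ref{rem:borel}, it follows that Proposition~\ref{prop:kry} holds for such $\sigma$ as well.
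\end{remark}

Let $C^{1/8}$ denote the H\"older space on $[0,1]\times\T$.

\begin{lemma}\label{lem:U}
Let $b$ be smooth, let $\sigma$ satisfy \eqref{eq:sigma}, and let $u$ solve \ref{Eq}. If $f$ is smooth and $\|f\|_{L_q\M^\alpha}\le2K$, then
\[
 \sup_{t,x}\|U^f[u]_t(x)\|_2\le C\|f\|_{L_1\Cw}^{\epsilon/2},\qquad\E\|U^f[u]\|_{C^{1/8}}+\E\|Z[u]\|_{C^{1/8}}\le C .
\]
\end{lemma}
\begin{proof}
Let $\xi_r=S_{t-r}f(r,u_r)(x)$. Apply \eqref{eq:weak} conditionally on $\F_r$, and then H\"older's inequality in time, which is possible because $\epsilon<\kappa$. This gives $|\E^r\int_r^t\xi_\rho\,d\rho|\le C\|f\|_{L_1\Cw}^\epsilon$. By \eqref{eq:kry}, $\E\int_0^t|\xi_r|\,dr\le C$. The first claim follows from
\[
 \E\Bigl|\int_0^t\xi_r\,dr\Bigr|^2=2\,\E\int_0^t\xi_r\cdot\E^r\int_r^t\xi_\rho\,d\rho\,dr .
\]

For $t\le t'$ let $\varrho=t'-t+|x-x'|^2$, and set $g_r=0$ for $r\le0$. For $r<t'$, the kernel $D_r(y)=|g_{t'-r}(x'-y)-g_{t-r}(x-y)|$ has integral at most $C(\varrho/|t-r|)^{1/4}$. By \eqref{eq:kry} and H\"older's inequality,
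\[
 \E^a\int_a^{t'}\!\!\int_\T D_r(y)|f(r,u_r(y))|\,dy\,dr\le C\varrho^{1/4}\int_a^{t'}|t-r|^{-\frac14}(r-a)^{-\frac\alpha4}\|f(r)\|_{\M^\alpha}\,dr\le C\varrho^{1/4}.
\]
By \eqref{eq:khas}, the increments of $U^f[u]$ are bounded by $C_m\varrho^{1/4}$ in every $L_m(\Omega)$. The same is true of $Z[u]$ by \eqref{eq:bdg}. Kolmogorov's theorem concludes the proof.
\end{proof}

We will combine this lemma with the interpolation inequality for random fields on $[0,1]\times\T$,
\begin{equation}\label{eq:int2}
 \E\|F\|_\infty\le C\bigl(\E\|F\|_{L_1}\bigr)^{1/17}\bigl(\E\|F\|_{C^{1/8}}\bigr)^{16/17}.
\end{equation}

\section{Stability in moment norms}\label{sec:moment}

\begin{proposition}\label{prop:kernel}
Let $b$ and $\sigma$ be smooth. For every $m\ge1$, $v\in\CC$, $x,z\in\T$ and $0\le s<t\le1$,
\[
 \|G^v_{s,t}(x,z)-g_{t-s}(x-z)\Id\|_m\le C_m(t-s)^\kappa k^1_{t-s}(x-z).
\]
\end{proposition}

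By our convention, $C_m$ depends on $b$ only through $K$. Fix an integer $n\ge8/\kappa$ and put $\theta=1/n$. In the next two lemmas the coefficients are smooth, $m\ge n$ is an integer, $\delta\le1$, and we assume that
\begin{equation}\label{eq:H}
 \|G^v_{s,t}(x,z)\|_{2m}\le A_1k^{10}_{t-s}(x-z)\quad\text{for all }v,x,z\text{ and }0<t-s\le\delta .
\end{equation}
Constants in these lemmas may depend on $A_1$, but not on $m$ or $\delta$. By \eqref{eq:H} and \eqref{eq:kry}, the bound \eqref{eq:grad} holds on intervals of length at most $\delta$, with exponent $\theta$ and also with exponent $1/2$.

\subsection{A square function estimate}

After a shift in time we consider $u=u^{0,v}$ on $[0,T]$, where $T\le\delta$. Fix $x,z\in\T$ and let $\phi_r$ be as in \eqref{eq:bridge}. For $\ell\ge1$ let $\tau=2^{-\ell}T$. Let $\mathcal I_\ell$ be the family of intervals $I=[a,a+\tau)\subset[0,T]$ whose left endpoint $a$ is an odd multiple of $\tau$. Put
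\[
 M_{a,r}(y)=\E^af_r(u_r(y)),\qquad X_I=\int_I\int_\T\beta(r)(r-a)^{-1/4}\phi_r(y)M_{a,r}(y)\,dy\,dr .
\]
The variable $X_I$ is nonnegative and $\F_a$-measurable.

\begin{lemma}\label{lem:square}
Under \eqref{eq:H}, $\ \bigl\|\sum_{I\in\mathcal I_\ell}X_I^2\bigr\|_m\le CmT^{2\kappa}2^{-\ell\kappa}$.
\end{lemma}
\begin{proof}
Let $a_0$ be the left endpoint of an interval of $\mathcal I_\ell$. By \eqref{eq:khas}, it suffices to show
\begin{equation}\label{eq:goal}
 \E^{a_0}\sum_{I:\,a\ge a_0}X_I^2\le C\tau^\kappa T^\kappa .
\end{equation}
For such $I$ let $L_I=\min(a-a_0,\,T-a-\tau)$, which is a multiple of $\tau$. At most two intervals have $L_I=0$. For these we use the deterministic bound $X_I\le C\tau^\kappa$, which follows from \eqref{eq:kry} and \eqref{eq:holder}.

\textbf{Step 1: one interval.} Suppose that $L=L_I\ge\tau$. Fix $r\in I$ with $r>a$, and put $a_1=a-L\ge a_0$. Then $L\le r-a_1\le2L$, and $\int\phi_r^2\le CL^{-1/2}$ by \eqref{eq:bridge}. The process
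\[
 N_\rho=\int_\T\phi_r(y)M_{\rho,r}(y)\,dy
\]
is a martingale, and $N_{a_1}\le CL^{-\alpha/4}$ by \eqref{eq:kry}. By \eqref{eq:clark} and It\^o's isometry,
\[
 \E^{a_1}N_a^2\le N_{a_1}^2+C\,\E^{a_1}\int_{a_1}^a\int_\T\Bigl|\int_\T\phi_r(y)\Gamma^{f_r}_{\rho,r}(u_\rho;y,w)\,dy\Bigr|^2dw\,d\rho .
\]
With exponent $1/2$, \eqref{eq:grad} reads
\[
 |\Gamma^{f_r}_{\rho,r}(u_\rho;y,w)|\le C(r-\rho)^{-\frac14-\frac\alpha8}M_{\rho,r}(y)^{1/2}k^5_{r-\rho}(y-w).
\]
By Young's convolution inequality, the integral over $w$ is therefore at most
\[
 C(r-\rho)^{-\frac12-\frac\alpha4}\int_\T\phi_r(y)^2M_{\rho,r}(y)\,dy .
\]
Since $\E^{a_1}M_{\rho,r}(y)=M_{a_1,r}(y)\le CL^{-\alpha/4}$, we find
\[
 \E^{a_1}N_a^2\le CL^{-\frac\alpha2}+CL^{-\frac12-\frac\alpha4}\int_{r-a}^{2L}\rho^{-\frac12-\frac\alpha4}\,d\rho\le CL^{\gamma-\frac\alpha2}(r-a)^{-\gamma},\qquad\gamma:=\frac\alpha{12}.
\]
The last step uses $\gamma>0$ and $\frac12+\gamma-\frac\alpha4>0$. The same bound holds for $\E^{a_0}N_a^2$. Minkowski's and H\"older's inequalities in $r$ now give
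\begin{equation}\label{eq:oneI}
\begin{aligned}
 \E^{a_0}X_I^2&\le CL^{\gamma-\frac\alpha2}\Bigl(\int_I\beta(r)(r-a)^{-\frac14-\frac\gamma2}\,dr\Bigr)^2\\
 &\le CL^{2\kappa}\Bigl(\frac\tau L\Bigr)^{\frac32-\frac2q-\gamma}\|\beta\|_{L_q(I)}^2 .
\end{aligned}
\end{equation}

\textbf{Step 2: summation.} Let $L=2^j\tau\le T$ with $j\ge0$. There are at most $CL/\tau$ intervals with $L_I\in[L,2L)$. The sum of $\|\beta\|^2_{L_q(I)}$ over them is at most $C(L/\tau)^{(1-2/q)^+}$. Moreover,
\[
 \frac32-\frac2q-\gamma-\Bigl(1-\frac2q\Bigr)^+=\min\Bigl(\frac12,\,2\kappa+\frac\alpha2\Bigr)-\frac\alpha{12}\ge\min\Bigl(\frac14,2\kappa\Bigr)\ge\kappa .
\]
By \eqref{eq:oneI}, these intervals contribute at most $CL^{2\kappa}(\tau/L)^\kappa=C\tau^\kappa L^\kappa$. Summing over $j$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Downward induction on moments}

\begin{lemma}\label{lem:step}
Under \eqref{eq:H}, for all $v,x,z$ and $0<t-s\le\delta$,
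\[
 \|G^v_{s,t}(x,z)-g_{t-s}(x-z)\Id\|_m\le Cm^3(t-s)^\kappa k^1_{t-s}(x-z).
\]
\end{lemma}
\begin{proof}
We keep the setting of Lemma~\ref{lem:square}, and abbreviate
\[
 J_r(y)=G_{0,r}(y,z),\qquad\zeta_r(y)=\nabla b(r,u_r(y))J_r(y),\qquad\mathbf k=k^1_T(x-z).
\]
By \eqref{eq:bridge},
\begin{equation}\label{eq:gk}
 g_{T-r}(x-y)\,k^2_r(y-z)\le C\,\mathbf k\,\phi_r(y).
\end{equation}
By \eqref{eq:bdg}, \eqref{eq:H} and \eqref{eq:gk}, the stochastic integral in \eqref{eq:G} has $L_m(\Omega)$ norm at most $C\sqrt m\,T^{1/4}\mathbf k$. Since $\kappa\le1/4$, it remains to bound
\[
 D=\int_0^T\!\!\int_\T g_{T-r}(x-y)\zeta_r(y)\,dy\,dr .
\]

\textbf{Step 1: the mean.} The rows of $\E\zeta_r(y)$ are $\Gamma^f_{0,r}(v;y,z)$, where $f$ runs over the components of $b(r)$. By \eqref{eq:grad0}, \eqref{eq:gk} and \eqref{eq:holder},
\[
 |\E D|\le C\,\mathbf k\int_0^T\beta(r)r^{-\frac{1+\alpha}4}\,dr\le CT^\kappa\mathbf k .
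\]

\textbf{Step 2: decomposition.} Let $r_\ell$ be the largest multiple of $2^{-\ell}T$ not exceeding $r$. The filtration is left-continuous, so $\E^{r_\ell}\zeta_r(y)\to\zeta_r(y)$ in $L_m(\Omega)$. Also $r_\ell=r_{\ell-1}$ unless $r$ lies in an interval of $\mathcal I_\ell$. Since $\nabla b$ is bounded, dominated convergence gives
\[
 D-\E D=\sum_{\ell\ge1}\Delta_\ell,\qquad\Delta_\ell=\sum_{I\in\mathcal I_\ell}(Y_I-\E^{a-\tau}Y_I),
\]
where, for $I=[a,a+\tau)$,
\[
 Y_I=\int_I\int_\T g_{T-r}(x-y)\,\E^a\zeta_r(y)\,dy\,dr .
\]
Each $\Delta_\ell$ is a sum of martingale differences for the filtration $(\F_{2j\tau})_j$.

\textbf{Step 3: a bound on $Y_I$.} By \eqref{eq:chain} and \eqref{eq:grad},
\[
 |\E^a\zeta_r(y)|\le C\beta(r)(r-a)^{-\frac{1+\theta\alpha}4}M_{a,r}(y)^{1-\theta}\,\hat J_{a,r}(y)\,k^2_r(y-z),
\]
where
\[
 \hat J_{a,r}(y)=\frac{(k^5_{r-a}*|J_a|)(y)}{k^2_r(y-z)} .
\]
By \eqref{eq:H} and \eqref{eq:bridge}, $\|\hat J_{a,r}(y)\|_{2m}\le C$. Now use \eqref{eq:gk}, and H\"older's inequality for the measure $\beta(r)\phi_r(y)\,dy\,dr$. We get
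\[
 |Y_I|\le C\,\mathbf k\,X_I^{1-\theta}R_I^\theta,\qquad R_I=\int_I\int_\T\beta(r)(r-a)^{-\frac{1+\alpha}4}\phi_r(y)\hat J_{a,r}(y)^n\,dy\,dr .
\]
By Minkowski's inequality and \eqref{eq:holder}, $\|R_I\|_{2m/n}\le CT^\kappa$. Hence $\|\sum_IR_I\|_{2m/n}\le C2^\ell T^\kappa$.

\textbf{Step 4: summation.} H\"older's inequality in $I$ gives
\[
 \Bigl(\sum_I|Y_I|^2\Bigr)^{1/2}\le C\,\mathbf k\Bigl(\sum_IX_I^2\Bigr)^{\frac{1-\theta}2}\Bigl(\sum_IR_I\Bigr)^\theta .
\]
Apply \eqref{eq:burk}, the Cauchy--Schwarz inequality on $\Omega$, and Lemma~\ref{lem:square}:
\begin{align*}
 \|\Delta_\ell\|_m&\le Cm^2\,\mathbf k\,\Bigl\|\sum_IX_I^2\Bigr\|_m^{\frac{1-\theta}2}\Bigl\|\sum_IR_I\Bigr\|_{2m/n}^\theta\\
 &\le Cm^3\,\mathbf k\,T^\kappa\,2^{-\ell(\frac{\kappa(1-\theta)}2-\theta)} .
\end{align*}
Since $\theta\le\kappa/8$, the last factor is at most $2^{-\ell\kappa/4}$. The sum over $\ell$ converges, and the lemma follows.
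\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
Fix an absolute constant $A\ge2$ with $2g_\tau\le Ak^1_\tau$ for all $\tau\le1$. Let $\nu=3/\kappa\ge12$ and $\delta_m=\delta_*m^{-\nu}$, where $\delta_*\le1$ is chosen below. For $m\in\{n,2n,4n,\dots\}$, consider the statement
\begin{equation}\tag{$\mathrm H_m$}
 \|G^v_{s,t}(x,z)\|_m\le Ak^1_{t-s}(x-z)\quad\text{for all }v,x,z\text{ and }0<t-s\le\delta_m .
\end{equation}
By \eqref{eq:apriori}, $(\mathrm H_m)$ holds for all sufficiently large $m$. How large depends on $\|\nabla b\|_\infty$, but this will not matter.

Suppose that $(\mathrm H_{2m})$ holds. Apply Lemma~\ref{lem:compose} with $j=\lceil2^\nu\rceil$. As $j\delta_{2m}\ge\delta_m$ and $\sqrt j/2\ge10$, we obtain \eqref{eq:H} with $\delta=\delta_m$ and a constant $A_1$ that depends only on $\kappa$. Lemma~\ref{lem:step} then gives, for $t-s\le\delta_m$,
\begin{equation}\label{eq:final}
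 \|G^v_{s,t}(x,z)-g_{t-s}(x-z)\Id\|_m\le C_*m^3(t-s)^\kappa k^1_{t-s}(x-z)\le C_*\delta_*^\kappa\,k^1_{t-s}(x-z).
\end{equation}
Here $C_*$ is independent of $m$, of $\delta_*$ and of the smoothness of the coefficients. Choose $\delta_*$ so that $C_*\delta_*^\kappa\le1$. Then \eqref{eq:final} implies $(\mathrm H_m)$.

By downward induction, $(\mathrm H_m)$ and \eqref{eq:final} hold for every $m\in\{n,2n,4n,\dots\}$. This proves the proposition when $t-s\le\delta_m$. For longer intervals, apply Lemma~\ref{lem:compose} with $j=\lceil4/\delta_m\rceil$. Other values of $m$ follow from Jensen's inequality.
\end{proof}

\begin{corollary}\label{cor:lip}
Let $b$ be smooth and let $\sigma$ satisfy \eqref{eq:sigma}. For $v,\tilde v\in\CC$ and $s<t$,
\[
 \|u^{s,v}_t(x)-u^{s,\tilde v}_t(x)-S_{t-s}(v-\tilde v)(x)\|_m\le C_m(t-s)^\kappa\,(k^1_{t-s}*|v-\tilde v|)(x).
\]
\end{corollary}
\begin{proof}
For smooth $\sigma$, integrate (F1) along the segment from $\tilde v$ to $v$ and use Proposition~\ref{prop:kernel}. Then pass to the limit as in Remark~\ref{rem:lip}.
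\end{proof}

\subsection{Perturbation by a forcing term}

From now on $\sigma$ satisfies only \eqref{eq:sigma}, and $W$ is a white noise for an arbitrary filtration.

\begin{lemma}\label{lem:force}
Let $b$ be smooth and let $u$ solve \ref{Eq}. Let $h$ be a bounded predictable field, let $H_t=\int_0^tS_{t-r}h_r\,dr$, and let $w$ solve $w_t=S_tv+U^b[w]_t+H_t+Z[w]_t$. Then for every $N\in\N$,
\[
 \sup_{t\le1}\E\|w_t-u_t\|_{L_1(\T)}\le CN\sup_{t\le1}\E\|H_t\|_{L_1(\T)}+CN^{-\kappa}\,\E\|h\|_{L_1([0,1]\times\T)} .
\]
The constant does not depend on the bound for $h$.
\end{lemma}
\begin{proof}
In this proof $\|\cdot\|$ is the norm of $L_1(\T)$, and $\Phi_{s,t}(\xi)$ is the value at time $t$ of the unforced solution started from an $\F_s$-measurable $\xi$. Put $d_{s,t}=w_t-\Phi_{s,t}(w_s)$. For a partition $a=t_0<\dots<t_J=t$, the flow property gives
\[
 d_{a,t}=\sum_{i<J}\Bigl(\Phi_{t_{i+1},t}(w_{t_{i+1}})-\Phi_{t_{i+1},t}\bigl(\Phi_{t_i,t_{i+1}}(w_{t_i})\bigr)\Bigr).
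\]
Apply Corollary~\ref{cor:lip} to each term, conditionally on $\F_{t_{i+1}}$, and integrate over $x$:
\begin{equation}\label{eq:fan}
 \E\Bigl\|d_{a,t}-\sum_{i<J}S_{t-t_{i+1}}d_{t_i,t_{i+1}}\Bigr\|\le C(t-a)^\kappa\sum_{i<J}\E\|d_{t_i,t_{i+1}}\| .
\end{equation}

Let $C'$ depend also on the bound for $h$. By Gr\"onwall's lemma, $\sup_x\|d_{s,r}(x)\|_2\le C'(r-s)$. Inserting this into the equation for $d_{s,r}$ gives
\[
 \sup_x\Bigl\|d_{s,r}(x)-\int_s^rS_{r-\rho}h_\rho(x)\,d\rho\Bigr\|_2\le C'(r-s)^{5/4}.
\]
Letting the mesh tend to zero in \eqref{eq:fan}, we obtain for all $a<t$
\[
 \E\|d_{a,t}-(H_t-S_{t-a}H_a)\|\le C(t-a)^\kappa\,\E\int_a^t\|h_r\|\,dr .
\]
Now use \eqref{eq:fan} with $a=0$ and $N$ equal intervals. It gives $\E\|w_t-u_t\|\le C\sum_i\E\|d_{t_i,t_{i+1}}\|$, and we bound each term by the last display.
\end{proof}

\begin{corollary}\label{cor:drift}
Let $b,\tilde b$ be smooth, and let $u,\tilde u$ solve \ref{Eq} and {\rm Eq($v;\tilde b$)}. Then $\E\|u-\tilde u\|_\infty\le C\|b-\tilde b\|_{L_1\Cw}^\eta$ with $\eta=\epsilon\kappa/68$.
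\end{corollary}
\begin{proof}
Let $D=\|b-\tilde b\|_{L_1\Cw}$; we may assume $D>0$. Apply Lemma~\ref{lem:force} with $w=\tilde u$ and $h_r=(\tilde b-b)(r,\tilde u_r)$. By Lemma~\ref{lem:U} and \eqref{eq:kry},
\[
 \sup_t\E\|\tilde u_t-u_t\|_{L_1(\T)}\le CND^{\epsilon/2}+CN^{-\kappa}.
\]
Choose $N=\lceil D^{-\epsilon/4}\rceil$. Since $D\le C$, the right side is at most $CD^{\epsilon\kappa/4}$. Conclude by \eqref{eq:int2} and Lemma~\ref{lem:U}.
\end{proof}

\section{Strong existence and identification of solutions}\label{sec:exist}

\begin{proposition}[Strong existence]\label{prop:exist}
Let $b\in L_q\M^\alpha$ be measure-valued, and let $u^j$ solve {\rm Eq($v;b^j$)} with $b^j$ from \eqref{eq:moll}. Then $u^j$ converges in $L_1(\Omega;C([0,1]\times\T))$ to a strong regularized solution $u$. If $b$ is a Borel function, then $u$ is also a strong solution in the usual sense.
\end{proposition}
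\begin{proof}
By Lemma~\ref{lem:moll} and Corollary~\ref{cor:drift}, $(u^j)$ is a Cauchy sequence. Its limit $u$ is continuous and adapted to the augmented filtration of $W$. By Remark~\ref{rem:borel}, $u$ satisfies \eqref{eq:kry} with $s=0$. In particular,
\[
 \sup_i\E\int_0^1\!\!\int_\T|b^i(r,u_r(y))|\,dy\,dr<\infty,
\]
and the same expectation is finite for $b$ itself when $b$ is a function.

Put $\psi_t=u_t-S_tv-Z[u]_t$. At each point $(t,x)$ we have $U^{b^j}[u^j]\to\psi$ and, for fixed $i$, $U^{b^i}[u^j]\to U^{b^i}[u]$ in probability. Apply Lemma~\ref{lem:U} to $u^j$ with $f=b^j-b^i$, and let $j\to\infty$. By Fatou's lemma,
\[
 \sup_{t,x}\|\psi_t(x)-U^{b^i}[u]_t(x)\|_2\le C\|b-b^i\|_{L_1\Cw}^{\epsilon/2},\qquad\E\|\psi-U^{b^i}[u]\|_{C^{1/8}}\le C .
\]
By \eqref{eq:int2}, $\E\|\psi-U^{b^i}[u]\|_\infty\to0$. So $u$ is a regularized solution.

Suppose that $b$ is a function. By \eqref{eq:kry} and Lemma~\ref{lem:moll}, for every $R$,
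\[
 \E\int_0^1\!\!\int_\T|b^i-b|(r,u_r(y))\,\I_{\{|u_r(y)|<R\}}\,dy\,dr\to0 .
\]
As $u$ is almost surely bounded, $\sup_t\|U^{b^i}[u]_t-U^b[u]_t\|_{L_1(\T)}\to0$ in probability. Hence $\psi=U^b[u]$.
\end{proof}

The next result gives both uniqueness statements. The drifts $b^j$ in it need not be the sequence \eqref{eq:moll}.

\begin{proposition}[Identification]\label{prop:ident}
Let $u$ be a continuous adapted field, and put $\psi_t=u_t-S_tv-Z[u]_t$. Let $b^j$ be smooth drifts, bounded in $L_q\M^\alpha$, and put $\psi^j=U^{b^j}[u]$. Suppose that
\begin{enumerate}[\rm(i)]
\item the random variables $V_j=\int_0^1\int_\T|b^j(r,u_r(y))|\,dy\,dr$ are bounded in probability;
\item $\sup_t\|\psi^j_t-\psi_t\|_{L_1(\T)}\to0$ in probability.
\end{enumerate}
Then the solutions $u^j$ of {\rm Eq($v;b^j$)} converge to $u$ in $L_1([0,1]\times\T)$, in probability.
\end{proposition}
\begin{proof}
The heat kernel belongs to $L_{5/2}([0,1]\times\T)$, so $\|\psi^j\|_{L_{5/2}}\le CV_j$. The field $\psi$ is continuous. By (i), (ii) and interpolation, $\psi^j\to\psi$ in $L_2([0,1]\times\T)$ in probability.

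Fix $i,j\in\N$ and $R,\eps>0$. Let $\vartheta$ be the first time $t$ at which
\[
 \int_0^t\!\!\int_\T(|b^i|+|b^j|)(r,u_r(y))\,dy\,dr\ge R\quad\text{or}\quad\int_0^t\|\psi_r-\psi^i_r\|^2_{L_2(\T)}\,dr\ge\eps^2,
\]
with $\vartheta=1$ if there is no such time. Let $w$ be the field of Lemma~\ref{lem:force} for the drift $b^j$ and the forcing $h_r=\I_{\{r\le\vartheta\}}(b^i-b^j)(r,u_r)$. Then
\[
 \|h\|_{L_1([0,1]\times\T)}\le R,\qquad\sup_t\|H_t\|_{L_1(\T)}\le R\wedge\sup_t\|\psi^i_t-\psi^j_t\|_{L_1(\T)} .
\]
On $\{t\le\vartheta\}$ we have
\[
 u_t-w_t=(\psi_t-\psi^i_t)+\bigl(U^{b^j}[u]_t-U^{b^j}[w]_t\bigr)+\bigl(Z[u]_t-Z[w]_t\bigr).
\]
The function $\varphi(t)=\E[\I_{\{t\le\vartheta\}}\|u_t-w_t\|^2_{L_2(\T)}]$ is integrable, because $b^j$ and $\sigma$ are bounded. By the local property of the stochastic integral and It\^o's isometry,
\[
 \varphi(t)\le3\,\E\bigl[\I_{\{t\le\vartheta\}}\|\psi_t-\psi^i_t\|^2_{L_2(\T)}\bigr]+C'_j\int_0^t(t-r)^{-1/2}\varphi(r)\,dr,
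\]
where $C'_j$ does not depend on $i$. Multiplying by $e^{-\lambda t}$ with $\lambda$ large and integrating, we get $\int_0^1\varphi\le C'_j\eps^2$. Together with Lemma~\ref{lem:force}, this gives for every $N$
\begin{align*}
 \E\bigl[1\wedge\|u-u^j\|_{L_1([0,1]\times\T)}\bigr]\le{}&\P(\vartheta<1)+C'_j\eps+CN^{-\kappa}R\\
 &+CN\,\E\Bigl[R\wedge\sup_t\|\psi^i_t-\psi^j_t\|_{L_1(\T)}\Bigr].
\end{align*}
By the $L_2$ convergence above, $\limsup_i\P(\vartheta<1)\le2\sup_l\P(V_l\ge R/2)$. Let $i\to\infty$, $\eps\to0$, $j\to\infty$ and $N\to\infty$, in this order. By (ii),
\[
 \limsup_j\E\bigl[1\wedge\|u-u^j\|_{L_1([0,1]\times\T)}\bigr]\le2\sup_l\P(V_l\ge R/2).
\]
By (i), the right side tends to zero as $R\to\infty$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Existence is Proposition~\ref{prop:exist}. Let $u,\tilde u$ be weak solutions with the same $v$ and $W$. Put
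\[
 V=\int_0^1\!\!\int_\T\bigl(|b(r,u_r(y))|+|b(r,\tilde u_r(y))|\bigr)\,dy\,dr,
\]
and define a finite Borel measure on $[0,1]\times\R^d$ by
\[
 \mu(A)=\E\Bigl[\frac1{1+V}\int_0^1\!\!\int_\T\bigl(\I_A(r,u_r(y))+\I_A(r,\tilde u_r(y))\bigr)\,dy\,dr\Bigr].
\]
Then $b\in L_1(\mu)$. By Lemma~\ref{lem:lusin}, there are smooth $b^j$, bounded in $L_q\M^\alpha$, with $b^j\to b$ in $L_1(\mu)$. Hence $\int_0^1\int_\T|b^j-b|(r,u_r(y))\,dy\,dr\to0$ in probability, and likewise for $\tilde u$. So both $u$ and $\tilde u$ satisfy the assumptions of Proposition~\ref{prop:ident} with this sequence. The solution $u^j$ of the Lipschitz equation Eq($v;b^j$) is a function of $W$ that does not depend on the filtration. It converges both to $u$ and to $\tilde u$. Since these fields are continuous, they are indistinguishable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Existence is Proposition~\ref{prop:exist}. By Proposition~\ref{prop:ident} for the sequence \eqref{eq:moll}, every regularized solution equals the limit constructed there. If $b$ is a function, that limit is a solution in the usual sense, so it is the solution of Theorem~\ref{thm:main}.
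\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
For the mollified drifts, \eqref{eq:stab1} follows from Corollary~\ref{cor:lip} and $g_t\le Ck^1_t$, and \eqref{eq:stab2} is Corollary~\ref{cor:drift}. Pass to the limit using Proposition~\ref{prop:exist}, Lemma~\ref{lem:moll} and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The convention \eqref{eq:conv} is not used here. We adapt the idea of the counterexample of Galeati and Gerencs\'er \cite{GG25}: a supercritical drift can carry the solution along a curve that outruns the noise. By assumption there is $\gamma\in(0,1/4)$ with $\gamma(1+d/p)>1-1/q$. Fix a unit vector $e$ and put, for $t>0$,
\[
 b(t,z)=\gamma t^{\gamma-1}e\,\I_{\{|z-t^\gamma e|\le t^\gamma/2\}} .
\]
Then $\|b(t)\|_{L_p}=Ct^{\gamma-1+\gamma d/p}$, so $b\in L_qL_p$.

For $i\in\{0,1\}$, let $u^i$ solve $u^i_t=it^\gamma e+Z[u^i]_t$. This is the equation with the deterministic drift $h^i_t=i\gamma t^{\gamma-1}e$. By Kolmogorov's theorem, $Z[u^i]$ is H\"older continuous in time of every order below $1/4$, uniformly in $x$. Therefore
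\begin{equation}\label{eq:sep}
 \lim_{t\to0}\sup_x|t^{-\gamma}u^i_t(x)-ie|=0\quad\text{almost surely}.
\end{equation}
In particular, the stopping time $\vartheta=1\wedge\inf\{t>0:\|Z[u^i]_t\|_\infty\ge t^\gamma/2\}$ is almost surely positive.

The field $\varphi_t=\sigma(u^i_t)^{-1}(b(t,u^i_t)-h^i_t)$ vanishes for $t<\vartheta$, and is bounded by $C\vartheta^{\gamma-1}$ afterwards. On each event $\{\vartheta>1/j\}\in\F_\vartheta$ it is bounded by a constant. Letting $j\to\infty$, we see that the stochastic exponential of $\iint\varphi\,dW$ has expectation one. By Girsanov's theorem, $u^i$ is a weak solution of Eq($0;b$) under a probability measure equivalent to $\P$. The limits \eqref{eq:sep} still hold almost surely under these measures, so the two laws are mutually singular.
\end{proof}

\appendix
\section{Approximation of the drift}\label{app}

The convention \eqref{eq:conv} is in force.

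\begin{lemma}\label{lem:moll}
The drifts $b^n$ in \eqref{eq:moll} are smooth, $\|b^n\|_{L_q\M^\alpha}\le\|b\|_{L_q\M^\alpha}$, and $b^n\to b$ in $L_1\Cw$. If $b$ is a function and $b\in L_q\M^{\alpha'}$ with $\alpha'<\alpha$, then $(b^n-b)\I_{B(0,R)}\to0$ in $L_q\M^\alpha$ for every $R$.
\end{lemma}
\begin{proof}
The first two claims follow from \eqref{eq:Pf} and the analogous bounds for derivatives of the Gaussian density. These bounds also give, for $\rho\le1$,
\[
 \|P_\rho(f-P_{1/n}f)\|_\infty\le C\rho^{-\alpha/2}\min\bigl(1,(n\rho)^{-1}\bigr)\|f\|_{\M^\alpha}.
\]
As $\alpha<3$, it follows that $\|f-P_{1/n}f\|_{\Cw}\le Cn^{-1/2}\|f\|_{\M^\alpha}$. Dominated convergence in $t$ gives the third claim. For the last claim, $b^n(t)\to b(t)$ in $L_1(B(0,R))$ for almost every $t$. Apply \eqref{eq:interp} and dominated convergence.
\end{proof}

\begin{lemma}\label{lem:lusin}
Let $b\in L_q\M^\alpha$ be a Borel function, and let $\mu$ be a finite Borel measure on $[0,1]\times\R^d$ with $b\in L_1(\mu)$. There are smooth $b^j$ with $b^j\to b$ in $L_1(\mu)$ and $\|b^j\|_{L_q\M^\alpha}\le\|b\|_{L_q\M^\alpha}+1$.
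\end{lemma}
\begin{proof}
The truncations $b\,\I_{\{|b|\le L,\ |z|\le L\}}$ converge to $b$ in $L_1(\mu)$ and have no larger norm. So we may assume that $b$ is bounded with bounded support. Choose uniformly bounded $b^j\in C^\infty_c$ that converge to $b$ in $L_1(\mu+\mathrm{Leb})$. Along a subsequence, $b^j(t)\to b(t)$ in $L_1(\R^d)$ for almost every $t$. By \eqref{eq:interp} with $\alpha'=0$ and dominated convergence, $b^j\to b$ in $L_q\M^\alpha$. Discard finitely many terms.
\end{proof}

\end{document}
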